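\documentclass{amsart}
\usepackage{amssymb}

\title[Finite length and spectral density]{Finite length and positive Novikov--Shubin invariants for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We consider matrices over the complex group algebra of an arbitrary word-hyperbolic group $G$. We show that, over the algebra of exponentially decaying functions on $G$, the cokernel of such a matrix is the direct sum of a projective module and a module of finite length $k$, and that the spectral density function of the matrix is $O(\eps^{1/k})$. Thus all Novikov--Shubin invariants over hyperbolic groups are positive, as predicted by Lott and L\"uck, and the finiteness that Paschke conjectured for eigenstates of the free group holds, in an algebraic form, for every hyperbolic group. We also show that the spectral measure of a selfadjoint matrix has a real-analytic density outside a closed set of Lebesgue measure zero.
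\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $G$ be a word-hyperbolic group, with word length $|\cdot|$ relative to a finite generating set. The group algebra ${\mathbb C}G$, the reduced C*-algebra $C^*_r(G)$ and the von Neumann algebra $L(G)$ will all be viewed as algebras of functions on $G$ under convolution. Matrices over them act from the right on rows with entries in $\ell^2(G)$, and $\tau$ is the canonical trace, extended to matrices without normalization. The right support of a matrix $y$ is the projection onto the closure of the range of $h\mapsto hy$; its left support is the right support of $y^*$. The spectral density function and the Novikov--Shubin invariant of $y$ are
$$F_y(\eps)=\tau\big(1_{(0,\eps^2]}(y^*y)\big),\qquad \alpha(y)=\liminf_{\eps\to0}\frac{\log F_y(\eps)}{\log\eps}.$$
We write $\A$ for the algebra of functions $f$ on $G$ such that $e^{\beta|\cdot|}f\in\ell^2(G)$ for some $\beta>0$, and $\A y$ for the left $\A$-module generated by the rows of $y$. When $G={\mathbb Z}$, the algebra $\A$ consists of the real-analytic functions on the circle.

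Our point of departure is the conjecture of W. L. Paschke \cite{P1} that a nonzero element of the group algebra of a free group lies in the left kernel of only finitely many pure states of the reduced C*-algebra. (See \cite{P2} and \cite{KS} for further cases.) For $G={\mathbb Z}$, it says that a Laurent polynomial has finitely many zeros on the circle. These zeros also have finite order, and that is why $F_y(\eps)$ is bounded by a power of $\eps$. J. Lott and W. L\"uck \cite{LL} conjectured such a bound, that is, $\alpha(y)>0$, for integral matrices over general groups. Both conjectures ask in effect whether the zeros of an element of a noncommutative group algebra can be counted.

We will show that over a hyperbolic group they can. Let $y$ be any matrix over ${\mathbb C}G$, or over $\A$, and let $s$ be its right support. Then $s$ is a matrix over $\A$, the module $\A s/\A y$ has finite length $k$, and
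$$F_y(\eps)\le C\eps^{1/k}$$
(Theorems \ref{length} and \ref{main}). This proves the positivity part of the Lott--L\"uck conjecture for all hyperbolic groups and their subgroups. The number $k$ also bounds the length of any chain of left kernels, taken in $\A$, of the states in Paschke's conjecture. We prove in addition that a selfadjoint matrix over ${\mathbb C}G$ has absolutely continuous spectrum, with analytic density, outside a closed null set (Theorem \ref{ac}). We do not prove that $\alpha(y)$ is rational, that the null set carries no singular continuous spectrum, or that Paschke's conjecture holds for hyperbolic groups in its original form, which counts unitary equivalence classes.

Positivity for arbitrary matrices was proved for virtually abelian groups by Lott \cite{Lo} and for virtually free groups by R. Sauer \cite{Sa}. Sauer's proof rests on the algebraicity of the Green function, as does the spectral theory of trees in \cite{Ao}. Positivity fails for some amenable groups \cite{Gr,KV}. The general estimates are logarithmic (see \cite{Lu,ES,Bo}). Those of \cite{Lu,ES} come from approximation by finite models, which is not always available here, since hyperbolic groups need not be sofic \cite{LM}. Our only inputs from the theory of hyperbolic groups are elementary geometry and the rapid decay property \cite{Jo,dlH}.

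The method is a substitute for division by a linear factor. If $\zeta y=0$ for a function $\zeta$ of moderate growth, and $\chi$ is a suitable cutoff, then $(\chi\zeta)y$ decays exponentially. When $G={\mathbb Z}$, $\zeta$ is a character and $\chi$ is the indicator of a half-line, this is just $y$ with one zero divided out. Commutators with cutoffs are the mechanism of P. A. Linnell's theorem on free groups \cite{Li}, which is used in \cite{P1}; there they have finite rank. For a different, purely algebraic, division algorithm in hyperbolic groups of large displacement, see \cite{AD}. Section \ref{shadows} sets up the cutoffs. In Section \ref{fluxes} we show that the vectors they produce are, modulo any of a large class of submodules, uniformly close to a finite dimensional space. The argument there combines an uncertainty principle in the manner of \cite{AB} with an inequality of Doeblin--Fortet type. Section \ref{series} deduces finite length, and Section \ref{density} treats the spectral measure.

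\section{Shadows and cutoffs}\label{shadows}

Write $d(x,u)=|x^{-1}u|$, let $S_r$ and $B_r$ be the sphere and ball of radius $r$ about $1$, and let $(u|u')_x=\frac12(d(x,u)+d(x,u')-d(u,u'))$. Thus
\begin{equation}\label{ident}
d(x,u)-2(z|u)_x=d(z,u)-d(x,z).
\end{equation}
Fix a positive integer $\delta$ such that $(u|u'')_x\ge\min\{(u|u')_x,(u'|u'')_x\}-\delta$ always holds, and fix $\beta_0>0$ with $e^{2\beta_0\delta}\le5/4$.

For a function $f$ on $G$ with scalar, row or matrix values, $|f|$ is the pointwise Euclidean norm and $xf$ is the left translate by $x$. For real $\beta$ put $\|f\|_\beta=\|e^{\beta|\cdot|}f\|_{\ell^2}$, and let $H_\beta$ be the corresponding Hilbert space; the size of the values will be clear from the context. Cutoffs and indicator functions multiply pointwise, and other products are convolutions. The letter $C$ stands for various constants.

The rapid decay property \cite{Jo,dlH} says that for some $\nu$,
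\begin{equation}\label{RD}
\|f\|_\op\le C\|(1+|\cdot|)^\nu f\|_0 .
\end{equation}
We record three consequences.

First, for $\beta>0$ we have $\|\,|f|\,\|_\op\le C\|f\|_\beta$ and $H_\beta H_{2\beta}\subset H_\beta$. So $\A$ is a *-subalgebra of $C^*_r(G)$.

Second, a matrix $a$ over $\A$ that is invertible over $C^*_r(G)$ is invertible over $\A$. This is the usual Combes--Thomas argument. Conjugation by the weight $e^{t\min(|\cdot|,l)}$ changes $a$ by an operator dominated by $(e^{t|\cdot|}-1)|a|$, whose norm is small for small $t$, uniformly in $l$.

Third, call $\zeta$ \emph{tempered} if $\|\zeta1_{S_r}\|_0$ grows at most polynomially. Products of a tempered function with elements of $\A$ converge absolutely, are tempered, and are associative. A positive matrix $a$ over $L(G)$ satisfies $\|a1_{S_r}\|_0\le C(1+r)^\nu\tau(a)$, by duality from (\ref{RD}). Hence any sequence of positive matrices of trace one has a subsequence converging in every $H_{-\beta}$, $\beta>0$, to a nonzero tempered function.

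The \emph{shadow} $O(x,D)$ is the set of $u$ with $(1|u)_x\le D$, or equivalently $(x|u)_1\ge|x|-D$. The following facts come directly from the definition of $\delta$.
\begin{itemize}
\item[(S1)] If $u\in O(x,D)$, then $|u|\ge|x|-D$ and $d(x,u)\le|u|-|x|+2D$.
\item[(S2)] If $|x|=|x'|$ and $O(x,D)$ meets $O(x',D)$, then $d(x,x')\le2D+2\delta$. Thus the shadows $O(x,D)$, $x\in S_r$, have bounded overlap, uniformly in $r$.
\item[(S3)] Let $|x'|\ge|x|+D'$. If $x'\in O(x,D)$, then $O(x',D')\subset O(x,D+\delta)$. If $O(x',D')$ meets $O(x,D)$, then $x'\in O(x,D+\delta)$.
\item[(S4)] If $u\in O(x,D)$ and $u'\notin O(x,D+\delta)$, then $(u|u')_x\le D+\delta$.
\end{itemize}

For $\chi:G\to{\mathbb C}$, put
$$\Lip_x(\chi)=\sup|\chi|+\sup_{u\ne u'}e^{2\beta_0(u|u')_x}|\chi(u)-\chi(u')|.$$
The functions for which this is finite are our \emph{cutoffs}. They form a Banach algebra $\CC$, independent of $x$, that contains the constants and the finitely supported functions. Let $\CC_x$ be the set of cutoffs supported in $O(x,2\delta)$ with $\Lip_x(\chi)\le1$.

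The standard chain construction (\cite{GH}, Chapter 7) gives a metric $d_x$ on $G$ with $\frac14e^{-2\beta_0(u|u')_x}\le d_x(u,u')\le e^{-2\beta_0(u|u')_x}$ for $u\neq u'$. By (S4), truncating the $d_x$-distance to a shadow yields functions $\omega_x,\psi_x:G\to[0,1]$ with $\Lip_x\le C$ such that
\begin{align*}
\omega_x&=1\text{ on }O(x,0),&\omega_x&=0\text{ off }O(x,\delta),\\
\psi_x&=1\text{ on }O(x,\delta),&\psi_x&=0\text{ off }O(x,2\delta).
\end{align*}
Order $S_r$, and for $x\in S_r$ put $\pi_x=\omega_x\prod_{x''<x}(1-\omega_{x''})$. By (S2), $\Lip_x(\pi_x)\le C$. The function $\phi_r=1-\sum_{x\in S_r}\pi_x$ takes values in $[0,1]$, vanishes where $|u|\ge r$, and equals $1$ where $|u|<r-\delta$.

\begin{lem}\label{deep}
Let $|x'|\ge|x|+L$ with $L\ge10\delta$, and let $\pi$ be supported in $O(x',2\delta)$. Then
$$\Lip_{x'}\big((\chi-\chi(x'))\pi\big)\le Ce^{-2\beta_0L}\Lip_x(\chi)\Lip_{x'}(\pi).$$
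In particular, $\Lip_{x'}(\chi\pi)\le C\Lip_x(\chi)\Lip_{x'}(\pi)$.
\end{lem}

\noindent{\bf Proof:} Since $(1|x)_{x'}\ge L$, (S4) gives $(x|u)_{x'}\le3\delta$ for $u$ in $O(x',2\delta)$. Hence $(u|u')_x\ge L+(u|u')_{x'}-6\delta$ for $u,u'$ in this shadow, which contains $x'$. Now use the product rule for differences.

\medskip

For the rest of this section, fix $0<\beta\le\beta_0$, and let $H$ be the space $H_\beta$ of rows of a fixed length. We need a norm on \emph{families} $E=(E_x)_{x\in S_r}$ in $H$ that allows us to sum over $x$. The obvious norm
$$\|E\|=\Big(\sum_x\|x^{-1}E_x\|_\beta^2\Big)^{1/2}$$
will not do, because the tails of the $E_x$ that point back toward $1$ can add up coherently. We will measure those tails in trace norm.

If $|x|\ge8\delta$, choose $x_*$ on a geodesic from $x$ to $1$ with $d(x,x_*)=8\delta$, and put $U_x=\{u:(x_*|u)_x\ge7\delta\}$. Otherwise put $U_x=\emptyset$. Then
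$$O(x,5\delta)\subset G\setminus U_x\subset O(x,8\delta).$$
Call $U=x^{-1}U_x$ the \emph{type} of $x$. There are finitely many types. For each type $U$, a family $E$ defines an operator $T_U:\delta_x\mapsto x^{-1}E_x$ from $\ell^2(\{x\in S_r\text{ of type }U\})$ to $H$. Put
$$N(E)=\sum_U\big(\|T_U\|_{\rm HS}+\|1_UT_U\|_{\rm tr}\big),$$
using the Hilbert--Schmidt and trace norms.

Call $E$ \emph{forward} if each $E_x$ vanishes on $U_x$; then $N(E)\le C\|E\|$. Call $E$ \emph{elementary} if $E_x=a(x)\,xf$ with $a\in\ell^2(S_r)$ and $f\in H$. Every family is the sum of a forward family $E^0$ and of elementary families, with $\|E^0\|+\sum\|a\|_0\|f\|_\beta\le N(E)$. So it suffices to check a bound in terms of $N(E)$ on these two kinds.

For a type $U$, let $U'=\{z:(z|u)_1\le4\delta\text{ for all }u\in U\}$. By (S4), $U'$ contains $x^{-1}O(x,3\delta)$ for every $x$ of type $U$. We have
\begin{equation}\label{hankel}
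\sum_{z\in U'}e^{\beta|z|}\,\|1_U\,zf\|_\beta^2\le C\|f\|_\beta^2 .
\end{equation}
Indeed, if $z\in U'$, $u\in U$ and $g=z^{-1}u$, then $|z|+|u|\le|g|+8\delta$ and $g\in O(z^{-1},4\delta)$. Thus $e^{\beta|z|+2\beta|u|}\le Ce^{-\beta|z|}e^{2\beta|g|}$, and by (S2) a given $g$ arises from boundedly many $z$ of each length.

Our basic operation is the commutator
$$[w,f]_\chi=(\chi w)f-\chi(wf),\qquad [w,f]_\chi(u)=\sum_z w(z)f(z^{-1}u)\big(\chi(z)-\chi(u)\big).$$

\begin{lem}\label{comm}
{\rm(a)} $\|[w,f]_\chi\|_\beta\le C\Lip_1(\chi)\|w\|_{-\beta/2}\|f\|_\beta$.

{\rm(b)} Let $\chi_x\in\CC_x$ for $x\in S_r$, let $f$ be a finite matrix with rows in $H$, and let $A$ be a matrix with rows $A_x$, $x\in S_r$. Then $E_x=[xA_x,f]_{\chi_x}$ satisfies $N(E)\le C\|A\|_{-\beta/2}\|f\|_\beta$. The constant does not depend on $r$ or on the sizes of the matrices.

{\rm(c)} If $\zeta$ is a tempered row, then $N\big(([\zeta,f]_{\chi_x})_{x\in S_r}\big)$ is bounded by a polynomial in $r$, uniformly in $\chi_x\in\CC_x$.
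\end{lem}

\noindent{\bf Proof:} (a) By (\ref{ident}), $e^{\beta|\cdot|}|[w,f]_\chi|\le\Lip_1(\chi)\,(e^{-\beta|\cdot|}|w|)*(e^{\beta|\cdot|}|f|)$. Apply (\ref{RD}) to the first factor.

(b) Part (a) gives the Hilbert--Schmidt bound. Let $f_j$ be the rows of $f$. Since $\chi_x$ vanishes on $U_x$, the operator $1_UT_U$ is the composite of
$$\delta_x\mapsto\big(e^{-\beta|z|/2}\chi_x(xz)A_{xj}(z)\big)_{j,\;z\in U'}\qquad\text{and}\qquad \delta_{(j,z)}\mapsto e^{\beta|z|/2}1_U\,zf_j .$$
These have Hilbert--Schmidt norms at most $\|A\|_{-\beta/2}$ and, by (\ref{hankel}), $C\|f\|_\beta$.

(c) For each $x$, split $\zeta$ into its parts on and off $O(x,2\delta)$. The first parts are handled by (b) and (S2), since $d(x,z)\ge\big||z|-r\big|$. The second parts give a forward family $E$ with $E_x$ supported in $O(x,2\delta)$. By (\ref{ident}),
$$e^{\beta d(x,\cdot)}|E_x|\le\big(e^{-\beta||\cdot|-r|}|\zeta|\big)*\big(e^{\beta|\cdot|}|f|\big),$$
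and (S2) and (\ref{RD}) finish the proof.

\begin{lem}\label{sum}
Let $E$ be a family on $S_r$, let $\Lambda_1,\Lambda_2,\ldots$ be disjoint subsets of $S_r$, and let $j\ge0$. Then
$$\sum_i\Big\|\sum_{x\in\Lambda_i}|E_x|\,1_{\{d(x,\cdot)\ge j\}}\Big\|_0^2\le Ce^{-\beta j}N(E)^2 .$$
\end{lem}

\noindent{\bf Proof:} For a forward family, use (S2). For an elementary one, the inner sum is $(|a|1_{\Lambda_i})*(|f|1_{\{|\cdot|\ge j\}})$, and the second factor has operator norm at most $Ce^{-\beta j/2}\|f\|_\beta$.

\medskip

Given $L\ge10\delta$ and $x\in S_r$, let $b(x)$ be a point of length $\max(r-L,0)$ on a geodesic from $1$ to $x$. By (S3), $O(x,3\delta)\subset O(b(x),\delta)$.

\begin{lem}\label{transfer}
Let $E$ be a family on $S_{r+L}$. Let $m_{xx'}$, for $x\in S_r$ and $x'\in S_{r+L}$, be scalar functions on $G$ such that:
\begin{itemize}
\item[(i)] $|m_{xx'}(u)|\le e^{-2\beta(x'|u)_x}$, and $m_{xx'}$ is constant on $U_x$;
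\item[(ii)] $m_{xx'}(u)=0$ unless $x'\in O(x,3\delta)$ or $u\in O(x,2\delta)$;
\item[(iii)] $m_{xx'}=0$ unless $x'\in O(b(x),3\delta)$.
\end{itemize}
Then the family of pointwise combinations $E'_x=\sum_{x'}m_{xx'}E_{x'}$ satisfies $N(E')\le CL^\nu e^{-\beta L/2}N(E)$.
\end{lem}

\noindent{\bf Proof:} Write $\hat E_x=e^{\beta d(x,\cdot)}|E_x|$, and likewise for $E'$. By (i) and (\ref{ident}), $e^{\beta d(x,u)}|m_{xx'}(u)|\le e^{-\beta L}e^{\beta d(x',u)}$. By (ii) and (S2), boundedly many $x$ contribute for given $x'$ and $u$. Grouping the $x$'s according to $b(x)$, we get
$$\|E'\|^2\le Ce^{-2\beta L}\sum_b\Big\|\sum_{x'\in O(b,3\delta)}\hat E_{x'}\Big\|_0^2 .$$
For forward $E$, the sum over $b$ is at most $C\|E\|^2$ by (S2). For elementary $E$, it is at most $CL^{2\nu}\|a\|_0^2\|f\|_\beta^2$ by (\ref{RD}) and (S2), because the $x'$ that occur lie within $2L+6\delta$ of $b$.

It remains to bound the trace norms. On $U_x$, only the $x'$ in $O(x,3\delta)$ contribute. If $E$ is forward, then for such $x'$ the support of $E_{x'}$ lies in $O(x',8\delta)\subset O(x,4\delta)$, so $E'$ is forward too. If $E$ is elementary, then
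$$1_U\,x^{-1}E'_x=\sum_{z\in U',\ |z|\ge L}\mu_{xz}\,a(xz)\,1_U\,zf,$$
where the scalars $\mu_{xz}$ have modulus at most $1$ and vanish unless $xz\in O(x,3\delta)$. This factors $1_UT_U$ into two Hilbert--Schmidt operators, of norms at most $C\|a\|_0$ by (S2) and $Ce^{-\beta L/2}\|f\|_\beta$ by (\ref{hankel}).

\section{Fluxes and their compactness}\label{fluxes}

Fix $0<\beta\le\beta_0$ and a matrix $y$ in $H_{2\beta}$ with $n$ columns. Let $H$ be the space $H_\beta$ of rows of length $n$. We call a linear subspace $J$ of $H$, not necessarily closed, \emph{admissible for $y$} if:
\begin{itemize}
\item it is invariant under left translation, contains the rows of $y$, and lies in the closure of $\ell^2y$;
\item whenever $Z$ is a finite matrix with rows in $J$ and $w$ is an $\ell^2$ row with $wZ=0$, we have $(\chi w)Z\in J$ for all $\chi$ in $\CC$.
\end{itemize}
In the second condition, $(\chi w)Z=[w,Z]_\chi$ belongs to $H$ by Lemma \ref{comm}(a). So the intersection of $H$ with the closure of $\ell^2y$ is admissible.

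Throughout this section $J$ is admissible, and $\equiv$ means congruence modulo $J$. It is essential that the constants do not depend on $J$. They depend on $y$ only through $n$, a bound for $\|y\|_{2\beta}$, and a majorant of $F_y$ that tends to $0$ at $0$.

\begin{lem}\label{cut}
For every $\kappa>0$ there are $R$ and $C$ with the following property. If $v=(v_x)_{x\in S_r}$ is a family in $J$ and $\chi_x\in\CC_x$, then $\chi_xv_x\equiv f_x+E_x$, where $f_x$ is supported in $xB_R$, $\|f\|\le C\|v\|$, and $N(E)\le\kappa\|v\|$.
\end{lem}

\noindent{\bf Proof:} Let $W$ be the matrix with rows $x^{-1}v_x$, so that $\|W\|_\op\le C\|W\|_\beta=C\|v\|$. Take a large integer $l$, and then $\eps>0$ with $F_y(\eps)\le1/(4|B_l|)$. Let $q=1_{(0,\eps^2]}(y^*y)$, and let $p$ be the left support of $Wq$. Then $\tau(p)\le\tau(q)=F_y(\eps)$.

On the Hilbert space of $S_r\times S_r$ matrices over $\ell^2(G)$, consider the orthogonal projections $\mathsf P:X\mapsto Xp$ and $\mathsf B:X\mapsto X1_{B_l}$. If $X=\mathsf BX$, then
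$$\|Xp\|_0\le\|X\|_\op\,\tau(p)^{1/2}\le|B_l|^{1/2}\|X\|_0\,\tau(p)^{1/2}\le\tfrac12\|X\|_0 .$$
Hence $\mathsf P(1-\mathsf B)\mathsf P\ge\frac34\mathsf P$. So there is a matrix $A$ that vanishes on $B_l$ and satisfies $Ap=p$ and $\|A\|_0\le\frac43\|p\|_0\le1$.

Now $(W-AW)q=0$, and the rows of $W-AW$ lie in the closure of $\ell^2y$. Therefore $W=AW+hy$ with $\|h\|_0\le C\eps^{-1}\|v\|$. Translating row $x$ of this equation by $x$ gives an $\ell^2$ relation
$$(xA_x)W+(xh_x)y-v_x=0$$
among vectors of $J$. By admissibility, $(\chi_x\,xA_x)W+(\chi_x\,xh_x)y\in J$, that is,
$$\chi_xv_x\equiv-[xA_x,W]_{\chi_x}-[xh_x,y]_{\chi_x}.$$
By Lemma \ref{comm}(b), the first family on the right has $N\le Ce^{-\beta l/2}\|v\|$. This is less than $\kappa\|v\|/2$ for suitable $l$. In the second family, restrict both $h$ and $y$ to $B_{R/2}$, and call the result $f$. By the same lemma, $\|f\|\le C\|h\|_0\|y\|_\beta$, and the error committed has $N\le Ce^{-\beta R/4}\|h\|_0\|y\|_{2\beta}$. Take $R$ large.

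\medskip

Let $v$ be a function on $G$ whose values are rows of length $n$. Consider a linear map $c:\CC\to H/J$ such that
$$c(1)=0,\qquad c(\theta)=\theta v+J\quad\text{for finitely supported }\theta .$$
Put
$$\Phi(r)=\sup_{\chi_x\in\CC_x\ (x\in S_r)}\ \inf\{N(E):E_x\in c(\chi_x)\text{ for all }x\in S_r\}.$$
We call $c$ a \emph{flux with source $v$} if $\Phi$ is finite and grows at most polynomially. We write $v_j^\sharp=\|v1_{S_j}\|_0$.

Representatives $\rho(\chi)\in c(\chi)$ will be chosen as follows. Suppose we have a list of functions, each in $K\CC_x$ for some $x\in S_r$, with each $x$ used boundedly many times. Given $M>\Phi(r)$, we can choose their representatives so as to form boundedly many families, each with $N\le KM$. For example, summing the $\rho(\pi_x)$ and using Lemma \ref{sum} gives a representative $\Sigma$ of $c(1-\phi_r)$ such that
\begin{equation}\label{radial}
\|\Sigma1_{S_j}\|_0\le Ce^{-\beta|j-r|/2}M\qquad\text{for all }j .
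\end{equation}

\begin{lem}\label{compact}
For every $\kappa>0$ there are $R$, $L$ and $C$ with the following property. Let $c$ be a flux with source $v$, let $\chi_x\in\CC_x$ for $x\in S_r$, and let
$$M>\max_{|j-r|\le2L}\big(\Phi(j)+v_j^\sharp\big).$$
Then $c(\chi_x)=f_x+E_x+J$, where $f_x$ is supported in $xB_R$, $\|f\|\le CM$, and $N(E)\le\kappa M$.
\end{lem}

\noindent{\bf Proof:} The idea is to close $c$ up, far behind $x$ and far ahead of it, to a vector of $J$, and then to cut that vector. Take $L\ge10\delta$. Let $x'$ range over $S_{r+L}$, and write $b=b(x)$ and $\phi=\phi_{r+L}$. Note that $\psi_b=1$ on the support of $\chi_x$. Put
$$\theta_{xx'}=(\chi_x-\chi_x(x'))\psi_b\pi_{x'} .$$
By (S3), $\psi_b\pi_{x'}=0$ unless $x'\in O(b,3\delta)$, and $\theta_{xx'}=0$ unless $x'\in O(x,3\delta)$. By Lemma \ref{deep}, $\psi_b\pi_{x'}\in C\CC_{x'}$ and $\theta_{xx'}\in Ce^{-2\beta L}\CC_{x'}$. Choose representatives for these functions and for the $\psi_b$ as described above. If $r\le L$, then $b=1$ and $\psi_b=1$, and we take $\rho(\psi_b)=0$.

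The vector
$$\tilde v_b=\psi_b\phi v-\rho(\psi_b)+\sum_{x'}\rho(\psi_b\pi_{x'})$$
represents $c(0)$, so it belongs to $J$. The family $(\tilde v_{b(x)})_{x\in S_r}$ has $\|\cdot\|\le C_LM$, where $C_L$ depends on $L$. Since
$$\chi_x=\chi_x\phi+\sum_{x'}\big(\chi_x(x')\psi_b\pi_{x'}+\theta_{xx'}\big),$$
the class $c(\chi_x)$ is represented by
$$\chi_x\tilde v_b+\chi_x\rho(\psi_b)+\sum_{x'}\big(\chi_x(x')-\chi_x\big)\rho(\psi_b\pi_{x'})+\sum_{x'}\rho(\theta_{xx'}).$$

The second term is a forward family. On the support of $\chi_x$ we have $d(x,u)\le d(b,u)-L+4\delta$ when $r>L$, so by (S2) this family has $N\le Ce^{-\beta L}M$.

Lemma \ref{transfer} applies to each of the boundedly many families that make up the third term, with multipliers equal to $\chi_x(x')-\chi_x$ or $0$. It applies to the fourth term with constant multipliers equal to $e^{-2\beta(L+6\delta)}$ or $0$, since $d(x,x')\le L+6\delta$ there. These two terms therefore have $N\le CL^\nu e^{-\beta L/2}M$.

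Fix $L$ so that the last three terms together have $N\le\kappa M/2$. Then apply Lemma \ref{cut} to the first term, with $\kappa/(2C_L)$ in place of $\kappa$.

\medskip

The next proposition says that a flux is controlled by its source, provided that one fixed finite dimensional space can be tested by suitable functionals. Distances are taken in $H$.

\begin{prop}\label{control}
There are $R$ and $\kappa>0$ with the following property. Let $c$ be a flux with source $v$. Let $\mathcal T$ be a set of linear functionals on $H$, of norm at most $1$ and vanishing on $J$, such that
\begin{equation}\label{detect}
\dist(f,J)\le2\sup_{\ell\in\mathcal T}|\ell(f)|+\kappa\|f\|_\beta\qquad\text{for all $f$ supported in }B_R .
\end{equation}
Suppose that each $\ell$ in $\mathcal T$ either vanishes on all left translates of all values of $c$, or has the form $\langle\cdot,\xi\rangle_{\ell^2}$ with $\xi$ in a given compact subset $\Xi$ of $\ell^2$. Then
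$$\Phi(r)\le C\sup_j e^{-\sigma|j-r|}v_j^\sharp ,$$
where $C$ and $\sigma>0$ may depend also on $\Xi$.
\end{prop}

\noindent{\bf Proof:} Fix $r$ and the $\chi_x$. Let $M$ exceed $\Phi(j)+v_j^\sharp$ for all $j$ within a large fixed distance of $r$. For a unit vector $a$ in $\ell^2(S_r)$, put $c_a=\sum_xa(x)\,x^{-1}c(\chi_x)$, and let $\|c_a\|$ be its quotient seminorm.

Apply Lemma \ref{compact} with $1/8$ in place of $\kappa$. For each type $U$, the operator associated with $f$ has rank at most some constant $m$. Let $\Pi$ be the projection onto the orthogonal complement of its kernel. Composed with $1-\Pi$, the family $c(\chi_x)$ is represented by $E$ composed with $1-\Pi$, and this composition increases neither the Hilbert--Schmidt nor the trace norm. Composed with $\Pi$, it is a sum of at most $m$ operators of rank one, each of which sends a unit vector $a$ to $c_a$. Hence
$$\inf\{N(E'):E'_x\in c(\chi_x)\}\le\tfrac18M+C_0\sup_a\|c_a\|,$$
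where $C_0$ is $2m$ times the number of types.

Apply Lemma \ref{compact} again, with a smaller number $\kappa'$; this determines $R$. We get $c_a=f+f'+J$, with $f$ supported in $B_R$, $\|f\|_\beta\le C'M$ and $\|f'\|_\beta\le\kappa'M$. By (\ref{detect}),
$$\|c_a\|\le2\sup_\ell|\ell(c_a)|+(3\kappa'+\kappa C')M .$$
Choose $\kappa'$, and then $\kappa$, so that $C_0(3\kappa'+\kappa C')\le1/8$.

It remains to estimate $\ell(c_a)$ for $\ell=\langle\cdot,\xi\rangle$ with $\xi$ in $\Xi$. All translates of $\xi$ are orthogonal to $J$. For $L'\ge10\delta$, represent $c(\chi_x)$ by $\chi_x\phi_{r+L'}v+\Sigma_x$, where $\Sigma_x=\sum_{x'\in S_{r+L'}}\rho(\chi_x\pi_{x'})$. By Lemma \ref{sum},
$$\sum_x\|\Sigma_x\|_0^2\le CM^2,\qquad\sum_x\|\Sigma_x1_{xB_{L'/2}}\|_0^2\le Ce^{-\beta L'/2}M^2 .$$
Pairing with $x\xi$ and summing against $a(x)$, we obtain
$$|\ell(c_a)|\le C\|\xi\|_0\sum_{|j-r|\le L'}v_j^\sharp+C\big(\|\xi1_{G\setminus B_{L'/2}}\|_0+e^{-\beta L'/4}\|\xi\|_0\big)M .$$
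As $\Xi$ is compact, we can fix $L'$ so that the last term is at most $M/(8C_0)$.

Altogether, there is an $L$ such that
$$\Phi(r)\le\tfrac12\max_{|j-r|\le L}\Phi(j)+C\max_{|j-r|\le L}v_j^\sharp\qquad\text{for all }r .$$
Let $e^{\sigma L}=\sqrt2$. The quantity $\Theta=\sup_je^{-\sigma|j-r|}\Phi(j)$ is finite, and the last inequality gives $\Theta\le\Theta/\sqrt2+C\sup_je^{-\sigma|j-r|}v_j^\sharp$. This proves the proposition.

\section{Supports; composition series}\label{series}

We will use Proposition \ref{control} three times. The first application allows us to factor matrices without leaving $\A$.

\begin{prop}\label{support}
The left and right supports of a matrix over $\A$ are matrices over $\A$.
\end{prop}

\noindent{\bf Proof:} It suffices to treat the right support $s$ of a matrix $y$ in $H_{2\beta}$. Let $V$ be the closure of $\ell^2y$. The space $J=V\cap H$ is admissible, and it is dense in $V$. For $v$ in $J$, put $c(\chi)=\chi v+J$. This is a flux with source $v$, because the forward family $(\chi_xv)$ has $N\le C\|v\|_\beta$.

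The functionals $\langle\cdot,\xi\rangle$ with $\xi\in V^\perp$ have common kernel $J$ in $H$, so they are dense in the annihilator of $J$. By compactness of the unit sphere in finite dimensions, finitely many of them, of norm at most $1$, satisfy (\ref{detect}). Proposition \ref{control} and (\ref{radial}) now give, for some $\sigma\in(0,\beta/4]$,
$$|\langle(1-\phi_r)v,\xi\rangle|^2\le C\Big(\sum_je^{-2\sigma|j-r|}\|v1_{S_j}\|_0^2\Big)\Big(\sum_je^{-2\sigma|j-r|}\|\xi1_{S_j}\|_0^2\Big)$$
for all $v$ in $J$ and $\xi$ in $V^\perp$. By continuity this holds for all $v$ in $V$.

Let $v$ be a row of $s$, and let $\xi$ be the same row of $1-s$. Then $\xi=-v$ away from the identity. Put $a_0=1$, and $a_j=\|v1_{S_j}\|_0$ for $j\ge1$. We get
$$\sum_{j\ge r}a_j^2\le C\sum_je^{-2\sigma|j-r|}a_j^2$$
for $r>\delta$, and hence for all $r\ge0$ after enlarging $C$. Multiply by $w(r)=e^{\eps\min(r,l)}$, where $0<\eps\le\sigma$, and sum over $r$. The result is
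$$\frac1{3\eps}\sum_{j\ge1/\eps}w(j)a_j^2\le C\sum_jw(j)a_j^2,$$
with $C$ independent of $\eps$ and $l$. For small $\eps$, this bounds $\sum_jw(j)a_j^2$ independently of $l$. Thus $v\in H_{\eps/2}$.

\medskip

The second application shows that dividing out a zero really produces something new.

\begin{lem}\label{new}
Let $Z$ be a matrix over $\A$ with left support $p$. Let $\zeta$ be a nonzero tempered row with $\zeta p=\zeta$ and $\zeta Z=0$.

{\rm(a)} If $0<2\gamma\le\beta_0$ and $Z,p\in H_{2\gamma}$, then for some cutoff $\chi$ the vector $(\chi\zeta)Z$ is not in the closure of $H_\gamma Z$ in $H_\gamma$.

{\rm(b)} For some cutoff $\chi$, the vector $(\chi\zeta)Z$ is not in $\A Z$.
\end{lem}

\noindent{\bf Proof:} (a) Suppose that all the vectors $(\chi\zeta)Z$ lie in the closure. The same is then true for the block matrix $(1-p,\,Z)$. Indeed, $h'=(\chi\zeta)(1-p)=[\zeta,1-p]_\chi$ belongs to $H_\gamma$, and $(h'+hp)(1-p,\,Z)=(h',hZ)$ for $h$ in $H_\gamma$. So we may assume that $h\mapsto hZ$ is injective on $\ell^2$.

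For $0<t\le1$, let $y_t=(t1,\,Z)$ and $J_t=\{(th,hZ):h\in H_\gamma\}$. This is the intersection of $H_\gamma$ with the closed space $\ell^2y_t$, so it is admissible for $y_t$, with $\gamma$ in the role of $\beta$. Since $F_{y_t}\le F_Z$, the constants of Section \ref{fluxes} do not depend on $t$. By Lemma \ref{comm}(c),
$$c_t(\chi)=\big(0,(\chi\zeta)Z\big)+J_t$$
is a flux. Its source is $(-t\zeta,0)$.

We use two kinds of functionals, both of which vanish on $J_t$. The first kind are the $(f_1,f_2)\mapsto\ell(f_2)$, where $\|\ell\|\le1$ and $\ell$ vanishes on $H_\gamma Z$. By our supposition they vanish on all translates of the values of $c_t$. The second kind are the inner products with $(\xi Z^*,-t\xi)$, for $\xi$ in a finite subset of $\ell^2$. Since $\ell^2Z^*$ is dense in $\ell^2$, we can choose this finite set so that, for all small $t$, these functionals have norm at most $1$ and compute $\|f_1\|_\gamma$ as accurately as we please on unit vectors $f=(f_1,f_2)$ supported in $B_R$. On the other hand,
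$$\limsup_{t\to0}\dist(f,J_t)\le\sqrt2\,\max\{\|f_1\|_\gamma,\ \dist(f_2,H_\gamma Z)\},$$
and by compactness this is uniform in such $f$. So (\ref{detect}) holds for all small $t$, with one compact set $\Xi$.

Proposition \ref{control} gives $\Phi_t(r)\le Ct(1+r)^i$ for some $i$. By (\ref{radial}), the class $c_t(1-\phi_r)=(t\phi_r\zeta,0)+J_t$ has a representative $\Sigma_t=(\Sigma_t',\Sigma_t'')$ with
$$\|\Sigma_t1_{S_j}\|_0\le Ct(1+r)^ie^{-\gamma|j-r|/2}.$$
Then $h_t=t^{-1}\Sigma'_t-\phi_r\zeta$ satisfies $h_tZ=\Sigma''_t$. Fix $r$ and let $t\to0$. The $h_t$ stay bounded in $\ell^2$, and $h_tZ\to0$, so $h_t\to0$ weakly by injectivity. Hence
$$|\zeta(u)|\le C(1+r)^ie^{-\gamma(r-|u|)/2}\qquad\text{whenever }r>|u|+\delta .$$
Letting $r\to\infty$ gives $\zeta=0$, a contradiction.

(b) For large $j$, let $\CC^{(j)}$ be the set of $\chi$ for which $(\chi\zeta)Z$ lies in the closure of $H_{1/j}Z$ in $H_{1/j}$. By Lemma \ref{comm}(a) this is a closed subspace of $\CC$, and by part (a) it is proper. By Baire's theorem, some $\chi$ lies in none of them.

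\begin{lem}\label{zero}
Let $D$ be a matrix over $\A$ with left support $p$ and right support $p'$. If $\A D\ne\A p'$, then there is a nonzero tempered row $\zeta$ with $\zeta p=\zeta$ and $\zeta D=0$.
\end{lem}

\noindent{\bf Proof:} If $F_D(\eps)=0$ for some $\eps>0$, then $D^*D+1-p'$ is invertible over $\A$. The rows of $p'=(D^*D+1-p')^{-1}D^*D$ then lie in $\A D$. So the projections $q_\eps=1_{(0,\eps^2]}(DD^*)$ are all nonzero. We have $q_\eps p=q_\eps$, and the coefficients of $q_\eps D$ are bounded by $\eps\,\tau(q_\eps)$. Take for $\zeta$ a nonzero row of a limit of $q_\eps/\tau(q_\eps)$ as $\eps\to0$.

\medskip

We can now count zeros.

\begin{thm}\label{length}
Let $y$ be a matrix over $\A$, with right support $s$. Then the $\A$-module $\A s/\A y$ has finite length $k$. If $k>0$, then $y=D_1D_2\cdots D_k$, where $D_j$ is a matrix over $\A$ with left support $p_{j-1}$ and right support $p_j$, and each module $\A p_j/\A D_j$ is simple.
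\end{thm}

\noindent{\bf Proof:} Fix $\beta\le\beta_0$ with $y,s\in H_{2\beta}$. We begin with a remark on any two finitely generated modules with $\A y\subset\A Z\subset\A Z'\subset\A s$. Let $p$ and $p'$ be the left supports of $Z$ and $Z'$. Both matrices have right support $s$, so $\tau(p)=\tau(p')$. By Proposition \ref{support}, we can write $Z=DZ'$ with $D=pDp'$ over $\A$. Then $D$ has left support $p$, and so, by comparison of traces, it has right support $p'$. The map $h\mapsto hZ'$ identifies $\A p'/\A D$ with $\A Z'/\A Z$. If this quotient is nonzero, Lemma \ref{zero} provides a nonzero tempered $\zeta=\zeta p$ with $\zeta D=0$. Then $\zeta Z=0$, and
\begin{equation}\label{step}
(\chi\zeta)Z=[\zeta,Z]_\chi=[\zeta,D]_\chi Z'\qquad\text{for all }\chi\in\CC .
\end{equation}

Let $\mathcal I$ be the set of modules between $\A y$ and $\A s$ that are generated by finitely many vectors of $H=H_\beta$. We claim that chains in $\mathcal I$ have bounded length. Let
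$$\A Z_0\subsetneq\A Z_1\subsetneq\cdots\subsetneq\A Z_l$$
be such a chain, with $Z_j\in H_\beta$ and, as we may assume, $Z_0=y$. Let $p_j$ be the left support of $Z_j$, and write $Z_{j-1}=D_jZ_j$ as above. Choose $0<\gamma\le\beta/2$ so that all the $p_j$ and $D_j$ lie in $H_{2\gamma}$. Put
$$J_j=H\cap H_\gamma Z_j .$$
These spaces increase with $j$, and they are admissible for $y$. To check the second condition, let $W\in H_\gamma$ and $w\in\ell^2$ satisfy $wWZ_j=0$. Then $wWp_j=0$, and so
$$(\chi w)WZ_j=\big([w,W]_\chi+[wW,p_j]_\chi\big)Z_j\in H_\gamma Z_j .$$

Take $R$ and $\kappa$ from Proposition \ref{control} for $y$ and $\beta$. They do not depend on the chain or on $\gamma$. Let $\mathcal N$ be a finite $\kappa/4$-net in the unit sphere of the space of vectors supported in $B_R$. The numbers $\sum_{f\in\mathcal N}\dist(f,J_j)$ lie in $[0,|\mathcal N|]$ and decrease with $j$. If $l>2|\mathcal N|/\kappa$, then at some step they decrease by less than $\kappa/2$. For that $j$,
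$$\dist(f,J_{j-1})\le\dist(f,J_j)+\kappa\|f\|_\beta\qquad\text{for all $f$ supported in }B_R .$$
So (\ref{detect}) holds for $J=J_{j-1}$, with $\mathcal T$ the unit ball of the annihilator of $J_j$.

Take $\zeta$ as in (\ref{step}) for $Z=Z_{j-1}$ and $Z'=Z_j$. By Lemma \ref{comm}(c), $c(\chi)=(\chi\zeta)Z_{j-1}+J_{j-1}$ is a flux, and its source is $0$. By (\ref{step}), its values lie in $J_j/J_{j-1}$. Proposition \ref{control} gives $\Phi(0)=0$. Since $\CC_1$ is the whole unit ball of $\CC$, every $(\chi\zeta)Z_{j-1}$ lies in the closure of $J_{j-1}$. This contradicts Lemma \ref{new}(a), and the claim is proved.

Now take a chain in $\mathcal I$ of the greatest length $k$. It runs from $\A y$ to $\A s$, so we may take $Z_0=y$ and $Z_k=s$. Then $y=D_1\cdots D_k$. It remains to see that each quotient $\A Z_j/\A Z_{j-1}$ is simple. Let $v\in\A Z_j\setminus\A Z_{j-1}$, and apply (\ref{step}) to the inclusion of $\A Z_{j-1}$ in $\A Z_{j-1}+\A v$. By Lemma \ref{new}(b), the larger module contains a vector $v'=[\zeta,Z_{j-1}]_\chi$ that is not in the smaller. This vector lies in $H$, so $\A Z_{j-1}+\A v'$ belongs to $\mathcal I$. By maximality it is all of $\A Z_j$. Hence $\A Z_{j-1}+\A v=\A Z_j$.

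\begin{rem}\label{states}
Let $y\in{\mathbb C}G$ be injective on $\ell^2(G)$, so that $s=1$. Let $\varphi_1,\ldots,\varphi_l$ be states of $C^*_r(G)$ with $y$ in their left kernels. Suppose that for each $j$, some element of $\A$ lies in the left kernels of $\varphi_1,\ldots,\varphi_{j-1}$ but not in that of $\varphi_j$. Then $l\le k$. Likewise, as $\xi$ ranges over the null vectors of $y$ in all representations of $C^*_r(G)$, the modules $\A\xi$ have among them at most $k$ nonisomorphic composition factors. This is the algebraic form of Paschke's conjecture mentioned in the introduction.
\end{rem}

\section{Regularity of the spectral measure}\label{density}

A simple module should correspond to a simple zero. The next proposition confirms this.

\begin{prop}\label{simple}
Let $D$ be a matrix over $\A$ with right support $p'$. If $\A p'/\A D$ is simple, then $F_D(\eps)\le C\eps$.
\end{prop}

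\noindent{\bf Proof:} Let $p$ be the left support of $D$, and put
$$a=\eps\,p\,(DD^*+\eps^2)^{-1},\qquad a'=\eps\,p'(D^*D+\eps^2)^{-1},\qquad t=\tau(a)=\tau(a').$$
Then $t\ge F_D(\eps)/(2\eps)$. By the spectral theorem,
$$\|a\|_0^2=\|a'\|_0^2\le t/\eps,\qquad\|aD\|_0^2=\|Da'\|_0^2\le\eps t .$$
Suppose the proposition is false. Then $t\to\infty$ along some sequence $\eps\to0$. Passing to a subsequence, we may assume that $a/t$ and $a'/t$ converge in every $H_{-\beta}$, $\beta>0$, to nonzero tempered matrices $\zeta$ and $\zeta'$. They satisfy $\zeta p=\zeta$, $\zeta D=0$, $p'\zeta'=\zeta'$ and $D\zeta'=0$.

For a cutoff $\chi$, the Cauchy--Schwarz inequality bounds every coefficient of
$$[a,D]_\chi\,a'=(\chi a)(Da')-\big(\chi(aD)\big)a'$$
by $2t\sup|\chi|$. Divide by $t^2$ and pass to the limit, using Lemma \ref{comm}(a). We get $[\zeta,D]_\chi\,\zeta'=0$.

Thus the submodule $\{v\in\A p':v\zeta'=0\}$ contains $\A D$ and all the rows of $(\chi\zeta)D$. By Lemma \ref{new}(b), it is strictly larger than $\A D$. It is not all of $\A p'$, since $p'\zeta'\ne0$. This contradicts simplicity.

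\medskip

Putting the pieces together, we have our main result.

\begin{thm}\label{main}
Let $G$ be a word-hyperbolic group, and let $y$ be a matrix over ${\mathbb C}G$ or over $\A$, with right support $s$. Let $k$ be the length of $\A s/\A y$, which is finite. If $k=0$, then $F_y$ vanishes near $0$. Otherwise
$$F_y(\eps)\le C\eps^{1/k}\qquad(\eps>0).$$
In particular, the Novikov--Shubin invariant of $y$ is positive.
\end{thm}

\noindent{\bf Proof:} If $k=0$, then $s=hy$ with $h$ bounded, so $y$ has closed range. Otherwise write $y=D_1\cdots D_k$ as in Theorem \ref{length}. There is an invariant subspace of $\ell^2p_{j-1}$, of von Neumann codimension $F_{D_j}(\eps)$, on whose nonzero vectors $\|hD_j\|_0>\eps\|h\|_0$. Pull these subspaces back to $\ell^2p_0$ and intersect them. On the intersection we have $\|hy\|_0>\eps^k\|h\|_0$ for $h\neq0$. Hence $F_y(\eps^k)\le\sum_jF_{D_j}(\eps)$, and this is at most $C\eps$ by Proposition \ref{simple}.

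\begin{rem}
{\rm(a)} The exponent is attained when $G$ is infinite cyclic with generator $u$ and $y=(u-1)^k$.

{\rm(b)} Spectral density functions do not change when a group is enlarged. So a regular covering of a finite complex whose deck group embeds in a hyperbolic group has positive Novikov--Shubin invariants in all degrees. It is therefore of determinant class, and its $L^2$-torsion is defined whenever it is $L^2$-acyclic (see \cite{Lu}).

{\rm(c)} If $y$ is selfadjoint, the theorem applies to every $y-\lambda$. Hence the continuous part of the spectral measure of $y$ vanishes on sets of Hausdorff dimension zero.
\end{rem}

We conclude by showing that much more is true at almost every point of the spectrum. The tool is a quadratic equation for the resolvent. It plays the part of the algebraic equations on trees in \cite{Ao}, and of the multiplicative estimates that S. Gou\"ezel \cite{Go} obtains at the edge of the spectrum from positivity.

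\begin{thm}\label{ac}
Let $y$ be a selfadjoint matrix over ${\mathbb C}G$, with spectral measure $\mu$ relative to $\tau$. There is a closed set $K\subset{\mathbb R}$ of Lebesgue measure zero, outside which $\mu$ is absolutely continuous with real-analytic density. The density is positive at almost every point of the spectrum of $y$.
\end{thm}

\noindent{\bf Proof:} For $|\gamma|\le\beta_0/2$, let $\mathcal B_\gamma$ be the Banach space of matrix-valued functions with norm $\sup_re^{-\gamma r}(1+r)^\nu\|X1_{S_r}\|_0$. For $g\ne1$, choose a vertex $m$ nearest the midpoint of a geodesic from $1$ to $g$. Using $d_m$, choose a cutoff $\chi_g$ with $\chi_g(1)=0$, $\chi_g(g)=1$ and $\Lip_m(\chi_g)\le C$. Put $Q(X,X')(1)=0$ and
$$Q(X,X')(g)=\big([X,y]_{\chi_g}X'\big)(g)=\sum_{u,u'}\big(\chi_g(u)-\chi_g(u')\big)X(u)\,y(u^{-1}u')\,X'(u'^{-1}g).$$
If $|g|=r$, $|u|=i$, $|u'^{-1}g|=j$ and $y(u^{-1}u')\ne0$, then $2(u|u')_m\ge|i-r/2|+|j-r/2|-C$. So by (\ref{RD}),
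$$\|Q(X,X')1_{S_r}\|_0\le C\sum_{i,j}e^{-\beta_0(|i-r/2|+|j-r/2|)}(1+i)^\nu\|X1_{S_i}\|_0\|X'1_{S_j}\|_0 .$$
Thus $Q$ is a bounded bilinear map from $\mathcal B_\gamma\times\mathcal B_{\gamma'}$ to $\mathcal B_{(\gamma+\gamma')/2}$. For nonreal $z$, the resolvent $X_z=(y-z)^{-1}$ satisfies $[X_z,y]_{\chi_g}=(\chi_gX_z)(y-z)$. It therefore solves the equation
\begin{equation}\label{quad}
X(g)=Q(X,X)(g)\qquad(g\ne1).
\end{equation}

Suppose that $X_0\in\mathcal B_{\gamma'}$ solves (\ref{quad}), and that $\gamma'<\gamma$. The derivative of $X\mapsto Q(X,X)$ at $X_0$ maps $\mathcal B_\gamma$ into $\mathcal B_{(\gamma+\gamma')/2}$. Followed by restriction to $G\setminus B_R$, it has norm less than $1/2$ on $\mathcal B_\gamma$ for all large $R$. By the implicit function theorem, the $X$ near $X_0$ in $\mathcal B_\gamma$ that satisfy (\ref{quad}) outside $B_R$ form a finite dimensional complex manifold, parametrized by $X|_{B_R}$.

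Fix $\gamma=\beta_0/2$, and let $\mathcal Z$ be the set of $(z,X)$ in ${\mathbb C}\times\mathcal B_\gamma$ that satisfy (\ref{quad}) and $X(y-z)=1$. For nonreal $z_0$, the resolvent $X_{z_0}$ is a matrix over $\A$, so it lies in $\mathcal B_{-2\eps}$ for some $\eps>0$. Apply the previous paragraph in both $\mathcal B_{-\eps}$ and $\mathcal B_\gamma$, with the same $R$. The two manifolds coincide near $X_{z_0}$, so all nearby solutions of (\ref{quad}) are in $\ell^2$. Hence near $(z_0,X_{z_0})$, the set $\mathcal Z$ is just the graph of $z\mapsto X_z$.

Next we claim that for almost every real $\lambda$, there is a sequence $z_j=\lambda+i\eps_j$, with $\eps_j\downarrow0$, along which $X_{z_j}$ is bounded in $\mathcal B_{\gamma/2}$. The spectral projections of $y$ satisfy $\|1_I(y)\|_{-\gamma/4}\le C\mu(I)$, because they are positive. So $X_z$ is the Cauchy transform of a measure of bounded variation with values in the Hilbert space $H_{-\gamma/4}$, and this space embeds in $\mathcal B_{\gamma/2}$. For a scalar measure $\eta$ and a bounded interval $I$, Kolmogorov's inequality gives
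$$\sup_{\eps>0}\int_I\Big|\int\frac{d\eta(t)}{t-\lambda-i\eps}\Big|^{1/2}d\lambda\le C_I\|\eta\|^{1/2}.$$
Pairing with a Gaussian vector and averaging extends this to measures with values in a Hilbert space. The claim follows from Fatou's lemma.

For such a $\lambda$, a subsequence of the $X_{z_j}$ converges in $\mathcal B_\gamma$ to some $X_0$ in $\mathcal B_{\gamma/2}$. Near $(\lambda,X_0)$, the set $\mathcal Z$ is then an analytic subset of a finite dimensional manifold. One of its finitely many local irreducible components contains infinitely many of the points $(z_j,X_{z_j})$. By what we showed above, this component is a curve on which $z$ is not constant. Parametrize it by $z=\lambda+t^q$, $X=X(t)$, for $t$ in a disc. By analytic continuation, $X(t)=X_{\lambda+t^q}$ on a sector that is mapped onto an upper half-disc about $\lambda$. So $\tau(X_z)$ is a convergent power series in $(z-\lambda)^{1/q}$ on that half-disc. In particular, it continues analytically across a punctured neighborhood of $\lambda$ in ${\mathbb R}$.

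Let $K$ be the set of real points across which $\tau(X_z)$ does not continue analytically from above. It is closed, and almost every real number is either outside $K$ or isolated in $K$. So $K$ is null. Stieltjes inversion gives the analytic density on ${\mathbb R}\setminus K$. On each component of this set, either the density has isolated zeros, or it vanishes identically. In the second case the component misses the spectrum, since $\tau$ is faithful.

\medskip

When $G$ is torsion-free, $C^*_r(G)$ has no nontrivial projections \cite{MY}, so the spectrum of a nonscalar selfadjoint element of ${\mathbb C}G$ is an interval. Theorem \ref{ac} shows that its absolutely continuous spectrum is this entire interval.

\end{document}
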